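\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hy}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Rr}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jw}{\langle w\rangle}
\newtheorem*{thone}{Theorem 1}
\newtheorem*{thtwo}{Theorem 2}
\newtheorem*{ththree}{Theorem 3}

\title{Quantum ergodicity without classical ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Our aim is to weaken the hypotheses of Zelditch's quantum ergodicity theorem for $C^*$ dynamical systems [Z.2, Theorem 1], and to show that the weaker hypotheses hold for Laplacians which the classical theorem does not reach. The main result (Theorem 2) is that in every dimension $n\geq3$ there is a smooth closed Riemannian manifold whose Laplacian is quantum ergodic and whose geodesic flow is not ergodic. Thus the converse of Shnirelman's theorem is false on closed manifolds.

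We first recall the background. Let $(M,g)$ be closed and connected, and let $\A$ be the norm closure of the algebra of classical pseudodifferential operators of order zero. An orthonormal eigenbasis $\{\varphi_j\}$ of $\Delta$, ordered by eigenvalue, defines states $\rho_j(A)=(A\varphi_j,\varphi_j)$. By the local Weyl law, their averages tend to the Liouville state $\omega(A)=\int_{S^*M}\sigma_A\,d\mu$. We call $\Delta$ {\it quantum ergodic} if, for every such basis, $\rho_j\to\omega$ along a subsequence of density one. This holds when the geodesic flow is ergodic ([Sn], [Z.1], [CV]).

The abstract version in [Z.2] concerns an action of $G=\R^n\times T^m\times\Z^k\times K$, with $K$ compact. It assumes that the spectrum is regular, that $(\A,\omega)$ is a $G$-abelian pair, and that $\omega$ is ergodic. The last two conditions enter through uniqueness of the vacuum, which is also the hypothesis in the recent work [H.M]. We keep only extremality of $\omega$, and we allow symmetries, such as time reversal, which are not automorphisms.

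So let $\A$ be any separable unital $C^*$ algebra, and let $\mathcal T$ be any set of positive unital linear maps of $\A$. Let $\{\rho_\alpha\}$ be a measurable family of $\mathcal T$-invariant states, indexed by a space with a measure $\nu$ and a measurable energy function $E\geq0$. We assume that $N(\lambda)=\nu\{E\leq\lambda\}$ is finite and positive for large $\lambda$.

\begin{thone}
Suppose that $N(\lambda)^{-1}\int_{E\leq\lambda}\rho_\alpha\,d\nu$ tends weak$^*$ to an extreme point $\omega$ of the set of $\mathcal T$-invariant states. Then there is a set $\mathcal S$ of indices such that

{\rm(a)} $\nu(\mathcal S\cap\{E\leq\lambda\})/N(\lambda)\to1$;

{\rm(b)} $\rho_\alpha\to\omega$ weak$^*$ as $E(\alpha)\to\infty$ with $\alpha\in\mathcal S$.
\end{thone}

Theorem 1 of [Z.2] is the case $\nu=\sum_\sigma(\operatorname{rank}\Pi_\sigma)\nu_\sigma$, or $\nu=\sum_\sigma m(\sigma)\nu_\sigma$, in the notation of that paper. For Laplacians we obtain:

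\subsection*{(0.1) Corollary}
{\it Suppose that $\Delta$ has simple spectrum, and that $\mu$ is ergodic for the group generated by the geodesic flow, the isometries of $M$ and the time reversal $(x,\xi)\mapsto(x,-\xi)$. Then $\Delta$ is quantum ergodic.}\medskip

Theorem 1 is soft: it carries out the convexity idea sketched in the introduction of [Z.2]. The difficulty is to decide whether (0.1) applies to any manifold with non-ergodic geodesic flow.

This is the converse problem of quantum ergodicity, which is left open in [Z.2]. There, and in [Su], classical ergodicity is recovered only under an additional condition on near-diagonal matrix elements. Gutkin [Gu] found counterexamples among planar billiards, and the idea of ergodic components exchanged by a symmetry is taken from his work. His construction depends on reflections at the boundary. We know of no earlier example on a closed manifold.

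\begin{thtwo}
Let $(B,g_0)$ be a closed connected hyperbolic manifold of dimension $d\geq2$, and let $k\geq1$. Every $C^\infty$ neighborhood of the product metric on $M=B\times(\R/2\pi\Z)^k$ contains a metric $g$ such that

{\rm(a)} $\Delta_g$ has simple spectrum and is quantum ergodic;

{\rm(b)} the geodesic flow has exactly $2^k$ ergodic components. They are open sets of Liouville measure $2^{-k}$.
\end{thtwo}

Since the spectrum is simple, (a) is also quantum ergodicity in the operator sense of [Z.2, (0.1)]. Hence the additional condition in [Z.2, Theorem 3(b)] cannot be dropped. Taking $k\geq2$ shows that in dimension $n\geq4$ quantum ergodicity does not even imply ergodicity modulo time reversal. Nor does it help to exclude isometries:

\begin{ththree}
If $k=1$, the metric in Theorem 2 can be chosen with trivial isometry group.
\end{ththree}

We do not settle the converse problem for closed surfaces, since our method needs $d\geq2$. We also do not know whether quantum ergodicity implies ergodicity of the whole group in (0.1).

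The metrics are given by an explicit formula in \S1. In \S2 we prove the theorems, assuming a statement about the geodesic flow which is proved in \S3. After a time change and an averaging transformation, the flow becomes partially hyperbolic on a noncompact manifold. We then adapt the density point method of Grayson--Pugh--Shub and Burns--Wilkinson ([G.P.S], [B.W]), and the method of Leguil--Zhang [L.Z] for obtaining accessibility. Their theorems do not apply directly, because our phase space is noncompact and our perturbations must be metrics of a special form. Ergodic metrics on products were constructed by different methods in [B.G] and [B.G.R].

\section{Perturbed product systems}

Fix $(B,g_0)$ and $k$. Let $a_0,b_0\in\p\Hy^d$ be endpoints of two different axes of elements of $\pi_1(B)$, and let $\gamma_*$ be the geodesic from $a_0$ to $b_0$. Its image in $B$ is not closed, and each end is asymptotic to a closed geodesic. It crosses these closed geodesics and itself only countably often. We can therefore fix small closed balls $D_1,\dots,D_k\subset B$ whose concentric doubles $2D_i$ are embedded and disjoint, and such that $\gamma_*$ passes through each $2D_i$ exactly once, along a diameter.

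By [U], we may choose a metric $g_B$, arbitrarily $C^\infty$ close to $g_0$, with simple spectrum $0=\mu_0<\mu_1<\cdots$. Then choose lengths $l_i$, arbitrarily close to $2\pi$, such that the numbers
$$\mu_j+m_1^2+\cdots+m_k^2,\qquad m_i\in(2\pi/l_i)\Z_{\geq0},\leqno(1.1)$$
are pairwise distinct. Almost every choice of lengths will do. Put $\T_i=\R/l_i\Z$, and identify $M$ with $B\times\T_1\times\cdots\times\T_k$ by rescaling. We write $(x,\tau)$ for points of $M$ and $(\xi,p)$ for covectors.

\subsection*{(1.2) Definition}
Let $\mathcal V$ be the Fr\'echet space of $k$-tuples $V=(V_1,\dots,V_k)$, where $V_i(x,\tau_i)$ is a smooth vector field on $B$ which depends smoothly on $\tau_i\in\T_i$, vanishes outside $D_i$, and is {\it odd} in $\tau_i$. For small $V$, the metric $g_V$ is the one with Hamiltonian
$$H=\tfrac12|\xi|_{g_B}^2+\tfrac12|p|^2+\sum_{i=1}^kp_i\,\xi(V_i(x,\tau_i)).$$

The reflections $\tau_i\mapsto-\tau_i$ are isometries of $g_V$. Hamilton's equations give
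$$\dot p_i=-p_i\,\xi(\p_{\tau_i}V_i).\leqno(1.3)$$
Hence the geodesic flow preserves each of the open sets
$$\Omega_\kappa=\{\kappa_ip_i>0\text{ for all }i\}\subset S^*M,\qquad\kappa\in\{\pm1\}^k.$$
Their union has full measure, and the reflections permute them transitively.

\subsection*{(1.4) Ergodicity Lemma}
{\it Let $g_B$ be close enough to $g_0$, and let $\U$ be a small enough convex open neighborhood of $0$ in $\mathcal V$. For $V$ in a residual subset of $\U$, the geodesic flow of $g_V$ is ergodic on every $\Omega_\kappa$.}

\section{Quantum ergodicity theorems}

\subsection*{Proof of Theorem 1}
The invariant states form a compact convex metrizable set. Let $\nu_\lambda$ be the distribution of $\rho_\alpha$ under the normalized restriction of $\nu$ to $\{E\leq\lambda\}$. Every limit of $\nu_\lambda$ has barycenter $\omega$. By Bauer's theorem [Ph, Proposition 1.4], the only probability measure whose barycenter is an extreme point is the point mass there. Hence $\nu_\lambda\to\delta_\omega$.

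Choose $\lambda_j\uparrow\infty$ such that $\nu_\lambda\{\operatorname{dist}(\cdot,\omega)>1/j\}\leq1/j$ for $\lambda\geq\lambda_j$. For each $j$, discard those $\alpha$ with $\lambda_j\leq E(\alpha)<\lambda_{j+1}$ and $\operatorname{dist}(\rho_\alpha,\omega)>1/j$. The remaining set $\mathcal S$ satisfies (b). If $\lambda_j\leq\lambda<\lambda_{j+1}$, every discarded state of energy at most $\lambda$ is farther than $1/j$ from $\omega$. This gives (a). \qed

\subsection*{Proof of Corollary (0.1)}
Let $\mathcal T$ consist of conjugation by $e^{it\sqrt\Delta}$, conjugation by isometries, and transposition of Schwartz kernels. On principal symbols these maps act by the geodesic flow, the isometries and time reversal. As the spectrum is simple, each $\varphi_j$ may be taken real, and isometries preserve it up to sign. So $\rho_j$ is $\mathcal T$-invariant.

An invariant state dominated by a multiple of $\omega$ vanishes on the compact operators. It is therefore given by a bounded invariant density on $S^*M$, which is constant by hypothesis. Thus $\omega$ is extreme, and Theorem 1 applies. \qed

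\subsection*{(2.1) Lemma}
{\it For $V$ in a residual subset of $\U$, the spectrum of $g_V$ is simple.}

\begin{proof}
Simplicity is a $G_\delta$ condition, so it suffices to prove density. By the Kato--Rellich theorem [K, Ch.~VII], the eigenvalues of $g_{tV}$, $0\leq t\leq1$, form analytic branches in each of the $2^k$ parity sectors. If no two branches coincide identically, the spectrum is simple for all but countably many $t$. We show that this holds for a residual set of $V$.

At $t=0$ the eigenfunctions are products of an eigenfunction $f$ of $g_B$ with factors $\cos m_i\tau_i$ or $\sin m_i\tau_i$. By (1.1), the spectrum in each sector is simple. Hence the first two Taylor coefficients $\lambda^{(1)},\lambda^{(2)}$ of a branch are continuous linear and quadratic forms in $V$. Given two branches with the same initial value, it suffices to find one $V$ for which these coefficients differ. They then differ on an open dense set, and there are only countably many pairs of branches.

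By (1.1), the two branches have the same $f$ and the same $m_i$. For some $i$ with $m=m_i>0$, one has the factor $\cos m\tau_i$ and the other $\sin m\tau_i$. Take $V_j=0$ for $j\ne i$. The other circles then split off, and we work on $B\times\T_i$, writing $\tau=\tau_i$. For $V_i=\chi(\tau)Z(x)$ the Rayleigh quotient is
$$\frac{\int(|\nabla u|^2+2t\chi\,\p_\tau u\,Zu)\,J_t}{\int u^2J_t},\qquad J_t=(1-t^2\chi^2|Z|^2)^{-1/2},$$
where norms and integrals refer to the product metric.

If $f$ is not constant, take $\chi=\sin2m\tau$. For the two normalized eigenfunctions $u$, the coefficients $\lambda^{(1)}=2\int\chi\,\p_\tau u\,Zu$ are opposite nonzero multiples of $\int_BZ(f^2)$. By unique continuation $f^2$ is not constant on $D_i$, so this integral is nonzero for some $Z$ supported there.

If $f$ is constant, take $\chi=\sin m\tau$, and let $Z\neq0$ be divergence free and supported in $D_i$. The first order perturbation of the operator annihilates functions of $\tau$. Therefore
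$$\lambda^{(2)}=\tfrac12\int|Z|^2\sin^2m\tau\,\big((\p_\tau u)^2-m^2u^2\big).$$
The last factor is a positive multiple of $\mp\cos2m\tau$ for the two eigenfunctions. So the two coefficients are opposite and nonzero.
\end{proof}

We now prove the other two theorems, assuming the Ergodicity Lemma.

\subsection*{Proof of Theorem 2}
Choose a small $V$ in the intersection of the residual sets of (1.4) and (2.1). The ergodic components of $g_V$ are the $\Omega_\kappa$, which proves (b). The reflections permute them transitively, so (0.1) gives (a). \qed

\subsection*{Proof of Theorem 3}
Here $k=1$, and we write $\tau=\tau_1$, $l=l_1$. By [Eb] we may assume that $g_B$ has no nontrivial isometries. Choose a further small ball $D_0$, disjoint from $2D_1$ and from the closure of $\gamma_*$. Enlarge $\mathcal V$ by allowing $V_1$ an additional summand, supported in $D_0$ and odd about $\tau=1$.

The proof of (1.4) in \S3 covers this larger space. Lemma (2.1) also persists: along a segment issuing from a $V$ with simple spectrum, all analytic branches are distinct. Time reversal exchanges $\Omega_+$ and $\Omega_-$. By (0.1), a residual set of $V$ therefore satisfies (a) and (b).

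The map $M\to(B,g_B)$ is a Riemannian submersion, with horizontal distribution $d\tau=g_B(V_1,dx)$. Choose $V$ in the residual set, very close to
$$\sin(2\pi\tau/l)\,Z_1+\sin(2\pi(\tau-1)/l)\,Z_0.$$
Here $Z_j$ is small, is supported in $D_j$, and has positive line integral along a diameter. Horizontal transport along these two diameters gives two circle diffeomorphisms. Each has a unique repelling fixed point, at $0$ and at $1$ respectively.

An isometry of $g_V$ permutes the two ergodic components, so it preserves their common boundary $\{p=0\}$. It therefore maps circle fibers to circle fibers, and covers an isometry of $g_B$, which is the identity. Over the connected set $B\setminus(D_0\cup D_1)$ the metric is a product, so the isometry acts there by one fixed isometry of the circle. This commutes with both transports, hence fixes $0$ and $1$, and is the identity. An isometry which is the identity on an open set is trivial. \qed

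\section{The classical dynamics of the examples}

We prove the Ergodicity Lemma in four parts:

(A) averaging; (B) holonomies; (C) the Hopf argument; (D) accessibility.

\noindent The ball $D_0$ of Theorem 3, if present, is treated like $D_1$ in (A), and plays no part in (D).

We fix a small $\eps>0$, depending only on $k$. The constants in the notation $O(\eps)$ are absolute. {\it Almost Lipschitz} means H\"older with exponent $1-O(\eps)$. A quantity is {\it small} if, once $\eps$ is fixed, it can be made as small as we wish by shrinking $\U$ and $g_B-g_0$. The word {\it close} is used in the same way.
\medskip

\noindent(A) {\bf Averaging.}
Let $\beta_i(\tau)$ be the flow of $V_i$ from time $0$ to time $\tau$. The flow of an odd field over a symmetric time interval is the identity. Hence $\beta_i$ has period $l_i$, and on $D_i$ it is even. Change variables by $x=\beta y$, where $\beta=\beta_1(\tau_1)\cdots\beta_k(\tau_k)$. The momenta conjugate to $(y,\tau)$ are $\eta=\beta^*\xi$ and $I_i=p_i+\xi(V_i)$, and
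$$2H=|I|^2+q(y,\tau;\eta),\qquad q=|\xi|_{g_B}^2-\sum_i\xi(V_i)^2.$$
The quadratic form $q$ is close to $|\eta|^2$, where $|\eta|$ now denotes the hyperbolic norm.

Let $P$ be the set of rays in $T^*M$ with $\eta\ne0$. We identify it with an invariant open subset of full measure in $S^*M$. Put $z=(y,\eta/|\eta|)$, $w=I/|\eta|$ and $c=(w,\tau)$. Then
$$P=\N\times C,\qquad\N=S^*_{g_0}B,\qquad C=\prod_i(\R\times\T_i).$$
After division by $|\eta|$, Hamilton's equations become
$$z'=X+Y,\qquad\tau_j'=w_j,\qquad w_j'=A_j+A_0w_j.\leqno(3.1)$$
Here $X$ is the geodesic field of $g_0$, and $Y,A_0,\dots,A_k$ are $C^\infty$ small and depend only on $(z,\tau)$. Over $D_i$ they depend only on $(z,\tau_i)$, and $A_j=0$ for $j\ne0,i$. Outside the balls they depend only on $z$, and $A_j=0$ for $j\neq0$. The flow (3.1) has the same orbits as the geodesic flow, and preserves the finite measure $|\eta|\,d\mu$.

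Give $\N$ the Sasaki metric, and give $C$ the complete metric
$$\sum_j\frac{dw_j^2+\eps^2d\tau_j^2}{1+w_j^2}.\leqno(3.2)$$
Each factor is a cylinder with two asymptotically hyperbolic cusps. Thus the universal cover of $P$ has bounded geometry, and uniform estimates are understood there. With $\jw=(1+|w|^2)^{1/2}$, an orthonormal frame on one factor is $e_1=\jw\p_w$, $e_2=\eps^{-1}\jw\p_\tau$. We have $[w\p_\tau,e_1]=-\eps e_2$ and $[w\p_\tau,e_2]=0$. So the flow of $v_0=\sum w_j\p_{\tau_j}$ has Lipschitz constant at most $e^{\eps|s|/2}$ at time $s$.

\subsection*{(3.3) Lemma}
{\it There is a diffeomorphism $\Theta$ of $P$ which transforms {\rm(3.1)} into a field $\X$ that is uniformly $C^4$ close to $X+v_0$. The map $\Theta$ is uniformly $C^1$ close to the identity, and equals the identity outside the balls. Over $D_i$ it transforms the variables $(z,\tau_i,w_i)$ among themselves.

The field $\X$ depends continuously on $V$. If $V$ depends affinely on finitely many small parameters $t$, then $\X$ is $C^4$ bounded jointly in the point and $t$, and $\p_t\Theta$ is $C^1$ bounded.}

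\begin{proof}
Work over $D_i$, and write $\tau=\tau_i$, $w=w_i$. Let $\Rr^m$ be the space of linear combinations of smooth fields on $\N$ and of
$$\jw\p_w,\qquad\p_\tau,\qquad\sum_{j\neq i}w_j\p_{w_j},\qquad\sum_{j\ne i}w_j\p_{\tau_j},$$
whose coefficients are smooth functions of $(z,\tau,w)$ and symbols of order $m$ in $w$. Then $[\Rr^m,\Rr^{m'}]\subset\Rr^{m+m'}$. By Gronwall's inequality, fields in $\Rr^0$ have complete flows which preserve each $\Rr^m$.

Our field is $F=w\p_\tau+R$ with $R\in\Rr^0$. Let $\tilde R$ be $R$ minus its mean in $\tau$, and suppose that $\tilde R\in\Rr^m$ with $m\leq0$. If $S^w$ denotes the coefficient of $\jw\p_w$ in a field $S$, then
$$[w\p_\tau,S]=w\,\p_\tau S-\jw S^w\p_\tau.$$
So we can solve $[w\p_\tau,S]=\tilde R$ for $|w|\geq1$, with $S\in\Rr^{m-1}$. To do so, take primitives of mean zero in $\tau$, treat the coefficient of $\p_\tau$ last, and cut off near $w=0$. Now
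$$(\exp S)^*F=F+[S,F]+\int_0^1(1-u)(\exp uS)^*[S,[S,F]]\,du.$$
Since $[S,R]\in\Rr^{m-1}$ and $[S,[S,F]]\in\Rr^{2m-1}$, the new oscillating part lies in $\Rr^{m-1}$. After four steps it lies in $\Rr^{-4}$.

A derivative along the orthonormal frame costs at most one factor $\jw$, and costs nothing on coefficients independent of $\tau$. Hence the new field is $C^4$ bounded, and each $S$ is $C^1$ bounded. Each $S$ is supported over $D_i$. Every step is continuous in $(g_B,V)$, is trivial at $(g_0,0)$, and may be differentiated in $t$ within the same symbol classes. All the assertions follow.
\end{proof}

From now on $(z,c)$ denote the transformed coordinates. Along an orbit, $\jw$ grows at most at the exponential rate $O(\eps)$.
\medskip

\noindent(B) {\bf Holonomies.}
The flow of $X+v_0$ expands and contracts at rate $1$ normal to the manifolds (geodesic)$\,\times\,C$, and at rate at most $\eps/2$ along them. We quote three standard consequences for its perturbation $\X$. They are usually stated on compact manifolds. Compactness serves only to bound the field uniformly in charts of a fixed size, and here Lemma (3.3) provides those bounds. Normally hyperbolic manifolds in bounded geometry are treated in [El, Chs.~3--4].

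Let $\Sigma_z\subset\N$ be the exponential image of a small ball in $X(z)^\perp$.
\smallskip

(i) {\it Persistence and shadowing} ([H.P.S, \S\S6--7], [El]). There is a homeomorphism $\Psi(z,c)=(\psi(z,c),c)$ of $P$, with $\psi(z,c)\in\Sigma_z$, which maps the orbits of a skew product
$$dz/ds=X(z),\qquad dc/ds=v(z,c)$$
onto those of $\X$. The maps $\psi(z,\cdot)$ and $v(z,\cdot)$ are uniformly $C^3$ bounded, and are $C^1$ close to $z$ and to $v_0$. The time $\bar s$ of $\X$ has $d\bar s/ds$ close to $1$. These objects depend continuously on $V$. The $C^3$ bounds hold jointly in $(c,t)$, since rescaled parameters can be treated as further central variables.
\smallskip

(ii) {\it Invariant bundles} ([H.P.S, \S5], [P.S.W, Theorem A]). There is an invariant splitting $TP=E^s\oplus E^c\oplus E^u$, with $E^c$ tangent to the manifolds $\Psi(\text{geodesic}\times C)$. The bundles $E^s,E^u$ are close to the stable and unstable bundles of $X$, and have rates $1+O(\eps)$. The rates on $E^c$ are $O(\eps)$. The three bundles, and the local strong stable and unstable manifolds, are almost Lipschitz functions of the base point. (The H\"older exponent is the gap in rates divided by the largest rate.)
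\smallskip

(iii) {\it Absolute continuity} ([B.P], [P.S]). In a foliation box for the strong stable or unstable foliation, volume is comparable, within constant factors, to the integral of leaf volume against a transverse measure.

\subsection*{(3.4) Lemma}
{\it The maps $\Psi$, $\Psi^{-1}$, $v$ and $d\bar s/ds$ are uniformly almost Lipschitz. The maps $z\mapsto\psi(z,\cdot)$ and $z\mapsto v(z,\cdot)$ are $\frac12$-H\"older for the $C^1$ norm in $(c,t)$.}

\begin{proof}
Let $d(z,z')=\delta$. The orbits through $\Psi(z,c)$ and $\Psi(z',c)$ stay in the tube formed by the discs $\Sigma$ along the geodesic of $z$, for $|s|\leq\log(1/\delta)-O(1)$. Compare them on the same discs, and split their difference into unstable, stable and $C$ components. At $s=0$ the $C$ component is $O(\delta)$. If the unstable component is the largest, it remains the largest and grows at rate $1-O(\eps)$. It is therefore $\lesssim\delta^{1-O(\eps)}$ initially. The stable component is treated in negative time. This proves the claim for $\Psi$, and hence for $v$ and $d\bar s/ds$.

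Two orbits which start at distance $\delta$ stay near each other for $|s|\leq(1-O(\eps))\log(1/\delta)-O(1)$. So do the geodesics which they shadow. These geodesics are therefore within $\delta^{1-O(\eps)}$ at time zero, which proves the claim for $\Psi^{-1}$. The last assertion follows by interpolation with the $C^3$ bounds.
\end{proof}

Let $\G$ be the manifold of orbits of $\X$ lifted to $S^*\Hy^d\times C$, and let $m$ be the smooth measure induced on $\G$ by Liouville measure. Choose smoothly a point $z(a,b)$ on the geodesic from $a$ to $b$, with $z_0=z(a_0,b_0)$ based outside all the $2D_i$. We write $(a,b,c)\in\G$ for the orbit through $\Psi(z(a,b),c)$. Two orbits are {\it forward asymptotic} if they meet the same strong stable manifold. {\it Backward asymptotic} orbits are defined in the same way.

\subsection*{(3.5) Lemma}
{\it The orbits forward asymptotic to $(a,b,c)$ are the orbits $(a',b,h^b_{a,a'}(c))$, $a'\neq b$, for certain $C^1$ diffeomorphisms $h^b_{a,a'}$ of $C$. Locally uniformly, these are bi-Lipschitz in $c$ and almost Lipschitz in $(a,a',b)$. They depend continuously on $V$, and have a $t$-derivative which is continuous in all variables. Asymptotic orbits have the same signs of $p_1,\dots,p_k$. The same statements hold in backward time.}

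\begin{proof}
Let $\Phi_z^s:C\to C$ be the fiber flow of the skew product. It has Lipschitz constant at most $e^{\eps|s|}$, and its first two derivatives in $(c,t)$ are $\lesssim e^{O(\eps)|s|}$. Let $z'$ lie on the strong stable manifold of $z$ for $X$, at distance $\delta\leq1$. Put
$$h_{z,z'}=\lim_{s\to\infty}(\Phi_{z'}^s)^{-1}\Phi_z^s.$$
The $s$-derivative of the map under the limit is the transported difference of the fields $v$ over two points at distance $\lesssim\delta e^{-s}$. By (3.4), the limit exists in $C^1$, jointly in $(c,t)$, and
$$d_{C^0}(h_{z,z'},\mathrm{id})\lesssim\delta^{1-O(\eps)},\qquad d_{C^1}(h_{z,z'},\mathrm{id})\lesssim\delta^{1/2}.\leqno(3.6)$$

These maps intertwine the fiber flows. Hence the orbits through $\Psi(z,c)$ and $\Psi(z',h_{z,z'}c)$ converge at rate $1-O(\eps)$, and are forward asymptotic. There are no other asymptotic orbits: such orbits share $b$, and distinct orbits over one geodesic cannot converge faster than $e^{-\eps s}$. Composing with a fiber flow gives $h^b_{a,a'}$, and (3.6) gives its regularity in $c,t,a,a'$.

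If $b$ moves by $\delta$, the local stable manifold moves by $\lesssim\delta^{1-O(\eps)}$, by (3.4) and (ii). The new forward class thus contains an orbit whose label is within $\delta^{1-O(\eps)}$ of $(a',b,h^b_{a,a'}(c))$. Sliding its backward endpoint to $a'$ and using (3.6) gives the regularity in $b$.

Finally, $\log(|p_i|/|\eta|)$ has small derivative along the flow, by (1.3) and (3.1). The distance to $\{p_i=0\}$ is $\gtrsim\min(1,|p_i|/|\eta|)$. So an orbit with $p_i\ne0$ stays at distance $\gtrsim e^{-\eps s}$ from this hypersurface. It cannot be asymptotic to an orbit on the hypersurface or on its other side.
\end{proof}

An {\it accessibility class} is a class of the equivalence relation on $\G$ generated by forward and backward asymptoticity.
\medskip

\noindent(C) {\bf The Hopf argument.}

\subsection*{(3.7) Lemma}
{\it If the lift of $\Omega_\kappa\cap P$ to $\G$ is a single accessibility class, then the geodesic flow is ergodic on $\Omega_\kappa$.}

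\begin{proof}
Let $A$ be an invariant Borel subset of $P$, lifted to $\G$. Forward Birkhoff averages of compactly supported continuous functions are constant on forward classes, and they are dense in the invariant $L^2$ functions. Hence $A$ agrees almost everywhere with a Borel union $A^+$ of forward classes. The same holds for backward classes.

For $\gamma=(a,b,c)$, put
$$Q_n(\gamma,R)=\{(\hat a,\hat b,\hat c):\ |\hat a-a|<e^{-n},\ |\hat b-b|<e^{-n},\ d(\hat c,c)<Re^{-n/2}\},$$
and for $R\geq1$ put
$$d_n(\gamma,R)=\frac{m(Q_n(\gamma,R)\setminus A)}{m(Q_n(\gamma,1/R))}.$$

{\it Density points exist.} Locally, $Q_n(\gamma',R)$ is covered by boundedly many sets $U$ such that $U\subset Q_n(\gamma,1/R)$ for all $\gamma\in U$. Hence
$$\int_{Q_n(\gamma',R)}\frac{dm(\gamma)}{m(Q_n(\gamma,1/R))}\lesssim_R1.$$
Let $K\subset A$ be compact. By Fubini's theorem, $\int_Kd_n(\gamma,R)\,dm\lesssim m(K_n\setminus A)$, where $K_n$ is the union of the boxes $Q_n(\gamma,R)$ with $\gamma\in K$. This tends to zero, since $K_n$ decreases to $K$. Passing to a subsequence of $n$, almost every $\gamma\in A$ satisfies $d_n(\gamma,R)\to0$ for all $R$. Call any $\gamma$ with this property a density point of $A$. We arrange the same for the complement of $A$, with the same subsequence. Taking $R=1$ shows that no point is a density point of both sets.

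{\it Stable plaques in a box have comparable volume.} By a plaque at $\gamma$ we mean the part $|\hat a-a|<e^{-n}$ of a forward class which meets $Q_n(\gamma,R)$. Follow the orbits of these plaques back to time $-s$, where $0\leq s\leq n$. Their geodesics are at mutual distance $\lesssim e^{s-n}$. By (3.4) and Gronwall's inequality, their $C$ components are at mutual distance
$$\lesssim e^{\eps s-n/2}+e^{-(1-O(\eps))(n-s)}.$$
So the orbits are within $O(e^{-(n-s)/3})$ of one another. Since $E^s$ is H\"older, their stable Jacobians over the whole time interval are comparable. At time $-n$ each plaque lies over a stable disc of $X$ of radius comparable to $1$. By (3.4) and (3.6), it then contains a leaf ball of fixed radius and is contained in another. Consequently the original plaques have volume comparable to a number $L_n(\gamma)$, with constants depending on $R$ but not on $n$.

{\it Density points propagate.} Let $\gamma'$ be forward asymptotic to $\gamma$. Forward classes are connected, so we may assume that both lie in one foliation box. Label the forward class of $(a,\hat b,\hat c)$ by $(\hat b,\hat c)$. Let $m^+$ be the transverse measure given by (iii), and put
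$$J_n(R)=\{|\hat b-b|<e^{-n},\ d(\hat c,c)<Re^{-n/2}\}.$$
By (3.5), moving endpoints by $e^{-n}$ changes a holonomy by $o(e^{-n/2})$. Hence there is a constant $\Lambda$ with the following property, for each $R>0$ and all large $n$. Each of $Q_n(\gamma,R)$ and $Q_n(\gamma',R)$ contains its plaques with labels in $J_n(R/\Lambda)$, and is contained in its plaques with labels in $J_n(\Lambda R)$. The factors $L_n$ cancel in the ratios, and we obtain
$$d_n(\gamma',R)\lesssim\frac{m^+(J_n(\Lambda R)\setminus A^+)}{m^+(J_n(1/(\Lambda R)))}\lesssim d_n(\gamma,\Lambda^2R).$$

The backward argument is the same. So the density points of $A$ form a union of accessibility classes, and so do those of its complement. Under the hypothesis, these two sets cannot both meet $\Omega_\kappa$. Hence $A$ is null or conull there.
\end{proof}

\noindent(D) {\bf Accessibility.}
We identify $C$ with the set of orbits over $\gamma_*$. As $z_0$ lies outside the balls, the part of $C$ in $\Omega_\kappa$ is the connected set $C_\kappa=\{\kappa_iw_i>0\text{ for all }i\}$.

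Put $r=2k=\dim C$ and $L=2r+1$. Fix unit speed arcs $a(\cdot),b(\cdot)$ in $\p\Hy^d$ issuing from $a_0,b_0$. For small $\delta>0$, $u\in[0,1]$ and $1\leq j\leq r$, let $h_{u,j}:C\to C$ be the holonomy around the rectangle
$$(a_0,b_0)\to(a(\delta u),b_0)\to(a(\delta u),b(\delta j))\to(a_0,b(\delta j))\to(a_0,b_0).$$
The steps are alternately forward and backward. Define
$$F(c,u)=h_{u_r,r}\circ\cdots\circ h_{u_1,1}(c),\qquad u\in[0,1]^r.$$
Thus $F(c,u)$ is joined to $c$ by a chain of $4r+1$ successively asymptotic orbits.

A {\it configuration} at $c$ consists of an index $j$ and points $u^1,\dots,u^L\in[0,1]^r$ with $u^\ell_j=\ell/L$. It is {\it degenerate} if $F(c,u^1)=\cdots=F(c,u^L)$. The use of many such loops, together with dimension theory, follows [L.Z].

\subsection*{(3.8) Lemma}
{\it If no configuration at $c$ is degenerate, then the accessibility class of $c$ meets $C$ in an open set.}

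\begin{proof}
The intersection is an orbit of the group of holonomies around closed chains. So it suffices to show that $F(c,[0,1]^r)$ has an interior point. If it has none, it has dimension at most $r-1$ [H.W, Ch.~IV]. It then has open covers of multiplicity at most $r$ and of arbitrarily small mesh.

Pull such a cover back to the cube, and pass to connected components. Lebesgue's covering theorem says that in a finite open cover of $[0,1]^r$ of multiplicity at most $r$, some member meets two opposite faces $u_j=0,1$. Being connected, this member meets every hyperplane $u_j=\ell/L$. Letting the mesh tend to zero, we obtain a degenerate configuration by compactness.
\end{proof}

\subsection*{(3.9) Lemma}
{\it Fix $V\in\U$ and a compact set $K\subset\bigcup_\kappa C_\kappa$. If $\delta$ is small enough, then for every configuration at a point $c\in K$, the derivative of $(F(c,u^\ell))_{\ell=1}^L\in C^L$ with respect to $V$ is surjective.}

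\begin{proof}
Constants may depend on $V$ and $K$, but not on $\delta$. A {\it central covector} along an orbit is a flow-invariant covector field $\zeta(s)$ which annihilates $E^s\oplus E^u\oplus\R\X$. Through $\Psi(z,\cdot)$ it is identified with a covector on $C$ transported by the fiber flow. Put $\varrho=\delta^{5/4}$.
\smallskip

{\it Step 1: perturbing one orbit.} Let $\gamma$ be an orbit near $(a_0,b_0,c)$, with $c\in K$. Let $(y(s),\tau_i(s))$ be its first passage through $D_i$, in the coordinates before averaging. Take tubular coordinates $(s,n')$ about the curve $y(s)$, and put $n=(n',\tau_i-\tau_i(s))$. Set
$$W=\phi(s)\,\chi(n/\varrho)\,\lambda(n)\,\p_s.\leqno(3.10)$$
Here $\p_s$ is the coordinate field on $B$, $\chi$ is a fixed cutoff equal to $1$ near $0$, and $\lambda$ is a linear form. The function $\phi$ is supported where $\tau_i(s)\ne0,l_i/2$. The excluded times are isolated, because there $V_i=0$ and $\tau_i'=p_i/|\eta|\neq0$. Extend $W$ to be odd in $\tau_i$. Then $\|W\|_{C^1}\lesssim1$ and $\|W\|_{C^2}\lesssim\varrho^{-1}$.

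Replacing $V_i$ by $V_i+t\beta_*W$ adds $t\,p_i\eta(W)$ to $H$. In the coordinates belonging to $t=0$, the perturbed orbits are those of $\X+t\Y$. The field $\Y$ is induced by the Hamiltonian field of $p_i\eta(W)$, divided by $|\eta|$. For an absolute constant $N$,
$$|\Y|\lesssim\jw^N,\qquad|\nabla\Y|\lesssim\varrho^{-1}\jw^N.\leqno(3.11)$$

Suppose that an open interval of the passage through $D_i$ is given for each $i$, and let $\zeta\ne0$ be a central covector along $\gamma$. We claim that
$$\int_{\text{first passage}}\langle\zeta,\Y\rangle\,d\bar s\neq0\leqno(3.12)$$
for some $i$, some $\lambda$, and some $\phi$ supported in the $i$th interval.

The restriction of the symplectic form to $P\subset S^*M$ is invariant, has kernel $\R\X$, and is bounded by a power of $\jw$. Comparing rates shows that $E^c$ is orthogonal to $E^s\oplus E^u$ for this form. By counting dimensions, $\zeta$ is therefore symplectically dual to a solution $J\in E^c$ of the linearized flow, defined modulo $\X$. Let $J_n$ be the variation of $n$ in the direction $J$. Since $W$ vanishes along the passage, the integral in (3.12) equals
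$$\pm\int p_i\,\frac{\eta(\p_s)}{|\eta|}\,\phi(s)\,\lambda(J_n(s))\,d\bar s.$$
This does not depend on $\varrho$, and $p_i\eta(\p_s)\ne0$.

If all these integrals vanish, then $J_n=0$ on the $i$th interval for every $i$. The direction of the curve $(y,\tau_i)$ determines $(z,w_i)$. So, after subtracting a multiple of $\X$, the $(z,\tau_i,w_i)$ components of $J$ vanish at some time $s_i$. By (3.3), this remains true in the averaged coordinates.

Modulo $\X$, the field $J$ corresponds to a solution $\dot c(s)$ of the linearized fiber equation. We have just shown that the $i$th block of $\dot c(s_i)$ is zero. In the orthonormal frames of (3.2), that equation is block diagonal up to small terms, and the $s_i$ are bounded independently of $K$. Hence every block of $\dot c(0)$ is at most a small multiple of $|\dot c(0)|$. Thus $\dot c=0$ and $\zeta=0$, which proves the claim.
\smallskip

{\it Step 2: separating the chains.} Consider the $L$ chains of a configuration. In the $\ell$th chain, let $\gamma_\ell$ be the orbit with endpoints $(a(\delta\ell/L),b(\delta j))$. These endpoints are at distance $\gtrsim\delta$ from those of every other orbit in the $L$ chains.

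Represent the orbits of each chain by the vertices of a path which starts at $\Psi(z_0,c)$ and consists of strong stable and unstable arcs. By (3.4) and (3.6), its length is $\lesssim\delta^{1-O(\eps)}$. The bundles are almost Lipschitz. So, in a chart, the path stays within $\delta^{2-O(\eps)}$ of the plane $E^s\oplus E^u$ through its initial point.

On the other hand, (3.4) shows that the vertex on $\gamma_\ell$ is at distance $\gtrsim\delta^{1+O(\eps)}$ from every other vertex. The direction of each such difference therefore tends to $E^s\oplus E^u$ as $\delta\to0$. For bounded time, the normalized displacement of the two $y$-curves is consequently close to a normal Jacobi field
$$\mathbf j(s)=e^s\mathbf j^u+e^{-s}\mathbf j^s$$
along $\gamma_*$, with $|\mathbf j^u|+|\mathbf j^s|$ comparable to $1$. The function $|\mathbf j|^2$ is uniformly convex. Hence $|\mathbf j(s)|\gtrsim|s-s_0|$ on the passage through $D_i$, for some $s_0$.

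Divide the middle half of that passage, once and for all, into more than $3L(4r+1)$ equal intervals. For each of the other orbits, discard the interval nearest to its $s_0$ and the two neighboring intervals. Some interval remains. On it, the $y$-curve of $\gamma_\ell$ is at distance $\gtrsim\delta^{1+O(\eps)}\gg\varrho$ from the first passages of all the other orbits. So a perturbation (3.10) along $\gamma_\ell$, made on this interval, is met on first passage by $\gamma_\ell$ alone.

There are only finitely many choices of intervals, and $K$ is compact. By Step 1, finitely many pairs $(\phi,\lambda)$ therefore suffice to make (3.12) at least $c_1|\zeta|$ in absolute value, for all these choices and all $\zeta$. Here $c_1>0$ is independent of $\delta$.
\smallskip

{\it Step 3: later passages.} All orbits of the chains follow $\gamma_*$ for $|s|\leq T=\log(1/\delta)-O(1)$. By the choice of the balls, they make no second passage through $D_i$ in this time. Orbits over $\gamma_*$ itself never make one.

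Fix one chain and a covector $\zeta$ at its endpoint $F(c,u)$. Transport $\zeta$ by the holonomies to a central covector on each orbit of the chain. Let $\dot\gamma$ be the $t$-derivative of an orbit of the chain, with $c$ and all endpoints fixed, in the coordinates belonging to $t=0$. The variational equation gives
$$\frac d{d\bar s}\langle\zeta,\dot\gamma\rangle=\langle\zeta,\Y\rangle.$$

Both $\zeta$ and $\dot\gamma$ grow at most like $e^{O(\eps)|s|}$. On two asymptotic half-orbits, their differences decay like $e^{-(1/2-O(\eps))|s|}$, by (ii), (3.4) and (3.6). The dependence of the coordinates on $t$ does not affect these bounds, since it contributes a field whose size and first derivatives are bounded by a power of $\jw$. So the boundary terms at infinity cancel in pairs.

The first and last orbits of the chain, and their neighbors over $\gamma_*$, miss the support of $W$. So $\Psi(z_0,\cdot)$ does not depend on $t$ near them. Integrating along the chain, we obtain
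$$\langle\zeta,\p_tF(c,u)\rangle=\sum\pm\int\langle\zeta,\Y\rangle\,d\bar s.\leqno(3.13)$$
The sum is over the $4r$ pairs of asymptotic half-orbits. The two members of a pair are integrated together, with opposite signs.

The geodesics of such a pair, suitably synchronized, are at distance $\lesssim\delta e^{-|s|}$. By (3.4), (3.6) and (3.11), the part $|s|\geq T$ of (3.13) is
$$\lesssim|\zeta|\int_T^\infty e^{O(\eps)s}\Big(\varrho^{-1}(\delta e^{-s})^{1-O(\eps)}+(\delta e^{-s})^{1/2}\Big)ds\lesssim|\zeta|\,\delta^{3/4-O(\eps)}.$$

Now let $(\zeta_1,\dots,\zeta_L)$ be a covector on $C^L$, normalized so that its largest entry $\zeta_\ell$ has norm $1$. By (3.6), the transport of $\zeta_\ell$ to $\gamma_\ell$ has norm $1+o(1)$. Choose $W$ along $\gamma_\ell$ as in Step 2. Then
$$\Big|\sum_{\ell'}\langle\zeta_{\ell'},\p_tF(c,u^{\ell'})\rangle\Big|\geq c_1-o(1)>0$$
for small $\delta$. So no nonzero covector annihilates the range of the derivative.
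\end{proof}

\subsection*{Proof of the Ergodicity Lemma}
For a compact $K\subset\bigcup_\kappa C_\kappa$, let $\U_K$ be the set of $V\in\U$ for which, for some $\delta$, no configuration over $K$ is degenerate. This set is open, by compactness and (3.5). We show that it is dense.

Given $V$, fix $\delta$ as in (3.9). The configurations over $K$ form a compact set, and the derivative in a fixed direction is continuous on it. Hence there is a finite dimensional affine family $V(t)$ through $V$ such that $t\mapsto(F_t(c,u^\ell))_\ell$ is a submersion on a fixed small ball, uniformly over all configurations.

The diagonal of $C^L$ has codimension $r(L-1)=2r^2$. For a given configuration, the parameters for which the $L$ points lie within $\theta$ of each other therefore have measure $\lesssim\theta^{2r^2}$. The configurations depend on $r+(r-1)L=2r^2-1$ real variables, so they have a $\theta$-net with $\lesssim\theta^{1-2r^2}$ elements. Since $F_t$ is almost Lipschitz, the parameters which admit a degenerate configuration have measure
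$$\lesssim\theta^{1-2r^2}\,\theta^{2r^2(1-O(\eps))}.$$
This tends to zero with $\theta$, provided that $\eps$ was chosen small in terms of $k$. Thus $V(t)\in\U_K$ for almost every small $t$, and $\U_K$ is dense.

Intersect the $\U_K$ over a countable exhaustion of $\bigcup_\kappa C_\kappa$. For $V$ in this residual set, (3.8) shows that accessibility classes meet each $C_\kappa$ in open sets. As $C_\kappa$ is connected, it lies in one class. By (3.5), every lifted orbit in $\Omega_\kappa\cap P$ is joined to an orbit over $\gamma_*$, and that orbit lies in $C_\kappa$. Lemma (3.7) completes the proof. \qed

\end{document}
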